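# Wasserstein barycenters: a central limit theorem, partial regularity, and holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for unregularized Wasserstein barycenters and their registration maps in every dimension, assuming that the population potentials are strongly convex with Lipschitz gradients. We also prove that the barycenter of smooth positive densities is smooth on an open set of full mass. Neither statement can be made unconditional. For open sets of data containing analytic positive densities on a ball, the barycenter has a hole and the optimal maps are discontinuous. The same construction gives empirical barycenters converging no faster than $n^{-1/4}$, and disproves the conjecture of Zemel and Panaretos that Karcher means are unique.

## 1. Introduction

Let $W$ be the quadratic Wasserstein distance on $\mathcal P_2(\mathbb R^d)$. We write a.c. for absolutely continuous and identify a.c. measures with their densities. The barycenter of $\mu^1,\dots,\mu^N$, with positive weights $\lambda_i$ summing to one, minimizes
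$$F(\nu)=\tfrac12\sum_i\lambda_iW^2(\nu,\mu^i).$$
The barycenter of a random measure $\mu$ minimizes $\mathbb E\,W^2(\cdot,\mu)$.

Zemel and Panaretos [ZP] prove that empirical barycenters and their registration maps are consistent. They compute barycenters by the *Procrustes iteration*, found independently in [ABCM]:
$$\gamma_{k+1}=\Big(\frac1N\sum_iT_{\gamma_k\to\mu^i}\Big)_\#\gamma_k ,$$
where $T_{\gamma\to\mu}$ is the optimal map. Its a.c. fixed points are called *Karcher means*. We address three questions that arise from this work.

### Previous results

**How does the empirical barycenter fluctuate?** Agueh and Carlier [AC17] conjectured a central limit theorem. It is known in special cases, notably dimension one and Gaussian measures [AC17, KSS], and for regularized barycenters [CEK, LGC]. As [CEK] explains, the barycenter solves a free boundary problem for a Monge–Ampère system, and this obstructs the delta method.

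The rate $n^{-1/2}$ is known, in nonasymptotic and dimension-free form, when the potentials are $\alpha$-strongly convex and $\beta$-smooth with $\beta-\alpha<1$ [LPRS]. See [LZC] for measures observed through samples. Under milder assumptions, [CDM] obtains the rate $n^{-1/30}$.

**Is the barycenter of smooth densities smooth?** For $N=2$ the problem reduces to a single optimal map. That map is regular for smooth positive densities on bounded convex domains [Caf], and regular outside a closed null set on general domains [FK, DF, GO]. For $N\ge3$ the density is known to be bounded [AC11]. The support need not be convex [SW]. To my knowledge, neither a regularity theorem for $N\geq3$ nor a counterexample to continuity on convex domains was known.

**Does the iteration find the barycenter?** Its limit points are Karcher means. These can be non-unique when the supports are disconnected [ABCM]. Zemel and Panaretos [ZP, Remark 2] conjectured uniqueness for bounded positive densities on a common open convex set $X$. Here either $X=\mathbb R^d$ and the densities are $C^1$, or $X$ is bounded and the densities are bounded below.

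### The central limit theorem

Let $K\subseteq\mathbb R^d$ be closed and convex, possibly all of $\mathbb R^d$. Let $\rho$ be an a.c. probability measure on $K$, and let $\varphi$ be a random $C^1$ function on $K$ with $\mathbb E|\varphi(x)|<\infty$. Put
$$b_\varphi(x,z)=\varphi(x)-\varphi(z)-\nabla\varphi(z)\cdot(x-z).$$
We assume the following, for arbitrary constants $0<\alpha\le\beta<\infty$ and $q>2$.

* **(H1)** $\frac\alpha2|x-z|^2\le b_\varphi(x,z)\le\frac\beta2|x-z|^2$ for all $x,z\in K$.
* **(H2)** $\mu=\nabla\varphi_\#\rho$ is concentrated on $K$, and $\mathbb E\int|y|^q\,d\mu<\infty$.
* **(H3)** $h:=\mathbb E\varphi-\frac12|x|^2\le0$ on $K$, with equality $\rho$-a.e.

Condition (H3) is the dual optimality condition expressing that $\rho$ is the barycenter of $\mu$. Up to an additive constant, it holds whenever $\mathbb E\nabla\varphi=\mathrm{id}$ on $K$, as in the deformation model of [ZP]. No regularity of the density or support of $\rho$ is assumed.

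Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\rho;\mathbb R^d)$. Let $\mathcal T$ be the closure of $\{\nabla\zeta:\zeta\in C_c^\infty(\mathbb R^d)\}$, and let $\Pi$ be the orthogonal projection onto $\mathcal T$. Let $A_\varphi$ be multiplication by the a.e. defined matrix $D^2\varphi$. On $\mathcal T$ define
$$S_\varphi=(\Pi A_\varphi^{-1}\Pi)^{-1},\qquad \mathcal H\xi=\mathbb E[S_\varphi\xi].$$
Both operators are self-adjoint with spectrum in $[\alpha,\beta]$. Measurability of $S_\varphi\xi$ follows from a Neumann series.

Let $(\varphi_i,\mu_i)$ be i.i.d. copies of $(\varphi,\mu)$. To allow for discrete observation, let $\hat\mu_i\in\mathcal P_2(K)$ be arbitrary estimates of $\mu_i$, possibly depending on $n$. Exact observation is the case $\hat\mu_i=\mu_i$. Let $\hat\rho_n$ be any measurably chosen equal-weight barycenter of $\hat\mu_1,\dots,\hat\mu_n$, and put
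$$\delta_n^2=\frac1n\sum_{i=1}^nW^2(\hat\mu_i,\mu_i),\qquad V_n=\frac1{\sqrt n}\sum_{i=1}^n(\nabla\varphi_i-\mathrm{id}).$$

**Theorem 1.** *Assume (H1)–(H3). Then*
$$W(\hat\rho_n,\rho)\le C(\alpha,\beta)\,\delta_n+O_P(n^{-1/2}).$$
*If $\sqrt n\,\delta_n\to0$ in probability, then in $L^2(\rho;\mathbb R^d)$*
$$\sqrt n\,(T_{\rho\to\hat\rho_n}-\mathrm{id})=\mathcal H^{-1}V_n+o_P(1)\ \Longrightarrow\ \mathcal N(0,\mathcal H^{-1}\Sigma\mathcal H^{-1}),$$
*where $\Sigma$ is the covariance operator of $\nabla\varphi-\mathrm{id}$. In that case, for each fixed $i$, the registration maps satisfy*
$$\sqrt n\,(T_{\mu_i\to\hat\rho_n}\circ\nabla\varphi_i-\mathrm{id})=A_{\varphi_i}^{-1}S_{\varphi_i}\mathcal H^{-1}V_n+o_P(1).$$

### Partial regularity

**Theorem 2.** *Let $k\ge0$ be an integer and $0<\sigma<1$. Suppose each $\mu^i\in\mathcal P_2(\mathbb R^d)$ is concentrated on an open set $X_i$, where it has a positive density $g_i\in C^{k,\sigma}_{\rm loc}$. Let $\rho$ be the barycenter for any positive weights.*

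*Then there are open sets $U$ and $U_i\subseteq X_i$, with $\rho(U)=1$ and $|X_i\setminus U_i|=0$, such that $\rho$ is positive and $C^{k,\sigma}_{\rm loc}$ on $U$, and each $T_{\rho\to\mu^i}:U\to U_i$ is a $C^{k+1,\sigma}_{\rm loc}$ diffeomorphism.*

The multi-marginal optimal map of Gangbo and Święch [GS] with source $\mu^i$ is $(T_{\rho\to\mu^j}\circ T_{\mu^i\to\rho})_j$; see [AC11]. So it too is regular outside a relatively closed null set.

### Counterexamples

Let $B_r$ be the open ball of radius $r$ about the origin. Fix an open convex set $X\supset\overline B_5$, such as a ball or $\mathbb R^d$. Call a tuple of measures *positive* if each has a bounded density that is positive on $X$ and zero elsewhere.

**Theorem 3.** *Let $d\ge2$. In each case below there is an open set $\mathcal O\subset\mathcal P_2(\mathbb R^d)^N$, containing a tuple supported in $B_5$, such that the conclusion holds for every positive tuple in $\mathcal O$.*

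**(a)** *Let $N\ge3$, with equal weights. The barycenter $\rho$ vanishes on $B_{1/2}$. Every $T_{\mu^i\to\rho}$, and every Gangbo–Święch map, is essentially discontinuous on a subset of $X$ of positive $(d-1)$-dimensional Hausdorff measure.*

**(b)** *Let $N\ge4$, with equal weights. There is a Karcher mean that is not the barycenter. Moreover, for every a.c. $\gamma_0$ in a nonempty open subset of $\mathcal P_2(\mathbb R^d)$, the Procrustes iteration stays a positive distance from the barycenter.*

**(c)** *Let $N=8$. There is a law on $\{\mu^1,\dots,\mu^8\}$ whose barycenter $\rho$ and empirical barycenters $\hat\rho_n$, from exact observations, satisfy*
$$\liminf_{n\to\infty}\mathbb P\big(W(\hat\rho_n,\rho)\ge c\,n^{-1/4}\big)\ge\tfrac13\qquad\text{for some }c>0.$$

Convolving with a narrow Gaussian and conditioning on $X$ shows that each $\mathcal O$ contains positive tuples with real-analytic densities. These are bounded below if $X$ is bounded.

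Thus Caffarelli's regularity theory fails for three marginals, and both cases of the Zemel–Panaretos conjecture are false. The central limit theorem conjectured by Agueh and Carlier holds under regularity of the maps, but not under regularity of the densities alone.

## 2. Proof of Theorem 1

We avoid the free boundary problem by expanding the transport cost to second order at $\rho$. Define
$$\mathcal D_\varphi(\nu)=\min\{E\,b_\varphi(Y,Z):Y\sim\nu,\ Z\sim\rho\},\qquad\nu\in\mathcal P_2(K).$$
Here $E$ is expectation over a coupling, with the sample held fixed. The use of this cost to control barycenters goes back to the variance inequality of [CMRS].

We first record some consequences of the hypotheses. By (H1), $\nabla\varphi$ and $\nabla h$ are Lipschitz, hence differentiable a.e. By (H3), $\nabla h=0$ and $D^2h=0$ at $\rho$-a.e. point. In particular $\mathbb E\nabla\varphi=\mathrm{id}$ $\rho$-a.e., so $\rho$ has a finite $q$-th moment by Jensen's inequality. Also $\nabla\varphi-\mathrm{id}\in\mathcal T$ [AGS, Theorem 8.5.1]. The Hilbert space central limit theorem therefore gives $V_n\Rightarrow\mathcal N(0,\Sigma)$ in $\mathcal T$.

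### 2.1 A second-order expansion

**Lemma 4.** *Fix $p\in\mathcal T$ and $M<\infty$. Let $(Z,Z+tU)$ and $(Z',Z'+tU')$ be couplings of $\rho$ with the same measure $\nu$, with $E|U|^2,E|U'|^2\le M^2$. Then*
$$E[p(Z)\cdot U]-E[p(Z')\cdot U']\to0\quad\text{as }t\downarrow0,$$
*uniformly over $\nu$ and the couplings.*

*Proof.* If $p=\nabla\zeta$ with $\zeta\in C_c^\infty$, both terms equal $t^{-1}\int\zeta\,d(\nu-\rho)+O(t)$. The general case follows by density. ∎

**Lemma 5.** *If $s\perp\mathcal T$, there is a process $(Z_t)_{0\le t\le1}$ with every $Z_t\sim\rho$ such that, in $L^2$ as $t\downarrow0$,*
$$(Z_t-Z_0)/t\to s(Z_0),\qquad f(Z_t)\to f(Z_0)\quad\text{for every }f\in L^2(\rho).$$

*Proof.* Since $\operatorname{div}(\rho s)=0$, the constant curve $\rho$ solves the continuity equation with velocity $s$. The superposition principle [AGS, Theorem 8.2.1] gives a process with marginals $\rho$ and $Z_t=Z_0+\int_0^ts(Z_r)\,dr$. The second limit holds for bounded continuous $f$, and hence for all $f$ by density. Taking $f=s$ gives the first. ∎

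**Proposition 6.** *Fix $\varphi$ satisfying (H1), $\xi\in\mathcal T$ and $M<\infty$. Put $p=S_\varphi\xi$ and $w=A_\varphi^{-1}p$. For $\nu=(\mathrm{id}+tu)_\#\rho\in\mathcal P_2(K)$ with $\|u\|\le M$, set*
$$\mathcal R=t^{-2}\mathcal D_\varphi(\nu)-\langle p,u\rangle+\tfrac12\langle p,\xi\rangle .$$
*Then, as $t\downarrow0$ and uniformly in $u$,*
$$\mathcal R\le\tfrac\beta2\|u-\xi\|^2+o(1).\tag{1}$$
*If $\mathrm{id}+tu=T_{\rho\to\nu}$ and $(Z,Z+tU)$ is optimal for $\mathcal D_\varphi(\nu)$, then also, uniformly,*
$$\mathcal R\ge\tfrac\alpha2E|U-w(Z)|^2-o(1)\ge\tfrac\alpha2\|u-\xi\|^2-o(1).\tag{2}$$

*Proof.* We have $\Pi w=\xi$ and $\langle w,A_\varphi w\rangle=\langle p,w\rangle=\langle p,\xi\rangle$. Let $\pi_K$ be the nearest-point projection onto $K$, and put $y_t(z)=\pi_K(z+tw(z))$. Then $|y_t(z)-z|\le t|w(z)|$. For interior $z$, we have $y_t(z)=z+tw(z)$ when $t$ is small. Dominated convergence gives
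$$\frac{y_t-\mathrm{id}}t\to w,\qquad\frac{\nabla\varphi(y_t)-\nabla\varphi}t\to p\quad\text{in }L^2(\rho),\qquad t^{-2}\!\int b_\varphi(y_t(z),z)\,d\rho\to\tfrac12\langle p,\xi\rangle .$$

Consider any coupling $(Z,Y)$ of $\rho$ and $\nu$, with $Y=Z+tU$ and $E|U|^2$ bounded. Apply the identity
$$b_\varphi(y,z)=b_\varphi(y',z)+(\nabla\varphi(y')-\nabla\varphi(z))\cdot(y-y')+b_\varphi(y,y')$$
with $y'=y_t(Z)$. By Lemma 4, $E[p(Z)\cdot U]=\langle p,u\rangle+o(1)$. Hence
$$t^{-2}E\,b_\varphi(Y,Z)-\langle p,u\rangle+\tfrac12\langle p,\xi\rangle=t^{-2}E\,b_\varphi(Y,y_t(Z))+o(1).\tag{3}$$
Up to $o(1)$, the right side lies between $\frac\alpha2E|U-w(Z)|^2$ and $\frac\beta2E|U-w(Z)|^2$.

Let $(Z_t)$ be the process of Lemma 5 for $s=w-\xi$. To prove (1), take $Z=Z_0$ and $Y=Z_t+tu(Z_t)$, which has law $\nu$. Then $U-w(Z)=(u-\xi)(Z_t)+o(1)$ in $L^2$, and (3) gives (1).

For (2), an optimal coupling has $E|U|^2\le\beta M^2/\alpha$ by (H1). So (3) gives the first inequality. Glue the process to this coupling so that $Z_0=Z$, and set $U'=(Y-Z_t)/t$. Then $U-w(Z)=U'-\xi(Z_t)+o(1)$ in $L^2$. Optimality of $\mathrm{id}+tu$ gives $E|U'|^2\ge\|u\|^2$. Lemma 4 gives $E[\xi(Z_t)\cdot U']=\langle\xi,u\rangle+o(1)$. Expanding the square proves the second inequality. ∎

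We will average these estimates over the sample. Let $\epsilon_\varphi(t)$ be the smallest nonnegative error for which (1) and the outer inequality of (2) hold. It is measurable, because the supremum over $u$ can be taken over countable dense sets. It is bounded in terms of $\alpha,\beta,M,\|\xi\|$. Thus $\mathbb E\epsilon_\varphi(t)\to0$, and
$$\frac1n\sum_{i=1}^n\epsilon_{\varphi_i}(n^{-1/2})=o_P(1).\tag{4}$$

### 2.2 The empirical problem

Put $t=n^{-1/2}$ and
$$\xi_n=\frac{T_{\rho\to\hat\rho_n}-\mathrm{id}}t,\qquad\mathcal D_n=\frac1n\sum_i\mathcal D_{\varphi_i},\qquad f_n=\frac1n\sum_i\varphi_i-\mathbb E\varphi .$$
Then $\nabla f_n=tV_n$ $\rho$-a.e.

Any barycenter of the $\hat\mu_i$ is the law of $n^{-1}\sum Y_i$ for some coupling with $Y_i\sim\hat\mu_i$. To see this, glue the optimal couplings along the barycenter and use that the Euclidean mean uniquely minimizes the sum of squares. In particular $\hat\rho_n$ is concentrated on $K$.

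**Step 1: the basic inequality.** We use a standard stability argument for strongly convex potentials (compare [MBNW]). Let
$$\psi_i(y)=\sup_{x\in K}\{x\cdot y-\varphi_i(x)\},\qquad c_i(x,y)=\varphi_i(x)+\psi_i(y)-x\cdot y .$$
The map $\nabla\psi_i$ is $\alpha^{-1}$-Lipschitz, and $\nabla\psi_i(\nabla\varphi_i(z))=z$. Also $c_i(x,\nabla\varphi_i(z))=b_{\varphi_i}(x,z)$. So, with $\Delta=|y-\nabla\varphi_i(z)|$ and $0<\theta<1$,
$$|c_i(x,y)-b_{\varphi_i}(x,z)|\le|x-z|\Delta+\frac{\Delta^2}{2\alpha}\le\theta\, b_{\varphi_i}(x,z)+\frac{\Delta^2}{\alpha\theta}.$$
By gluing, the optimal $c_i$-cost between $\nu$ and $\hat\mu_i$ differs from $\mathcal D_{\varphi_i}(\nu)$ by at most $\theta\mathcal D_{\varphi_i}(\nu)+W^2(\hat\mu_i,\mu_i)/(\alpha\theta)$.

The difference $\frac12|x-y|^2-c_i(x,y)$ equals $\frac12|x|^2-\varphi_i(x)$ plus a function of $y$. Averaging over $i$ and using $h\le0$, minimality of $\hat\rho_n$ gives, for all $\nu\in\mathcal P_2(K)$,
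$$(1-\theta)\mathcal D_n(\hat\rho_n)-\int f_n\,d(\hat\rho_n-\rho)\le(1+\theta)\mathcal D_n(\nu)-\int f_n\,d(\nu-\rho)-\int h\,d\nu+\frac{2\delta_n^2}{\alpha\theta}.\tag{5}$$

**Step 2: linearizing $f_n$.** Fix $L$ with $L(q-2)>1$. Put $R=n^L$ and $\omega(x)=(|x|-R/2)_+^2$. We claim that, with probability tending to one,
$$|b_{f_n}(x,z)|\le n^{-1/3}|x-z|^2+C\big(n^{-2}+\omega(x)+\omega(z)\big)\qquad\text{for all }x,z\in K.\tag{6}$$

For fixed $x\ne z$, the ratio $b_{f_n}(x,z)/|x-z|^2$ is an average of centered i.i.d. variables bounded by $\beta/2$. By Hoeffding's inequality, it exceeds $n^{-1/3}$ in absolute value with probability at most $2e^{-cn^{1/3}}$.

Take a union bound over pairs in a net of $K\cap\overline B_R$ of mesh $n^{-2}/R$. This net has polynomially many points. Since $b_{f_n}$ is $CR$-Lipschitz on $(K\cap\overline B_R)^2$, we get (6) there. If $\max(|x|,|z|)>R$, then
$$|b_{f_n}(x,z)|\le\tfrac\beta2|x-z|^2\le8\beta(\omega(x)+\omega(z)).$$
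This proves (6).

The moment bounds give $\int\omega\,d\rho=o(1/n)$ and $\mathbb E\int\omega\,d\mu=o(1/n)$. Since $\omega$ is convex and $\sqrt\omega$ is 1-Lipschitz,
$$\int\omega\,d\hat\rho_n\le\frac1n\sum_i\int\omega\,d\hat\mu_i\le2\delta_n^2+o_P(1/n).$$
Integrating (6) along the optimal map, we obtain
$$\Big|t^{-2}\!\int f_n\,d(\hat\rho_n-\rho)-\langle V_n,\xi_n\rangle\Big|\le n^{-1/3}\|\xi_n\|^2+Cn\delta_n^2+o_P(1).\tag{7}$$

**Step 3: the rate.** Take $\nu=\rho$ and $\theta=1/2$ in (5). Since $\mathcal D_n\ge\frac\alpha2W^2(\cdot,\rho)$, (7) gives
$$(\alpha/4-n^{-1/3})\|\xi_n\|^2\le\|V_n\|\,\|\xi_n\|+Cn\delta_n^2+o_P(1).$$
This proves the first assertion. From now on assume $n\delta_n^2=o_P(1)$, so that $\|\xi_n\|=O_P(1)$.

**Step 4: the limit.** Fix $\xi=\nabla\zeta$ with $\zeta\in C_c^\infty$. Put
$$u_t=\frac{\pi_K(\mathrm{id}+t\xi)-\mathrm{id}}t,\qquad\nu_t=(\mathrm{id}+tu_t)_\#\rho.$$
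Then $|u_t|\le|\xi|$ and $u_t\to\xi$ in $L^2(\rho)$. Since $h$ vanishes to second order $\rho$-a.e., dominated convergence gives $\int h\,d\nu_t=o(t^2)$. By (6),
$$t^{-2}\int f_n\,d(\nu_t-\rho)=\langle V_n,\xi\rangle+o_P(1).$$

The law of large numbers gives $n^{-1}\sum S_{\varphi_i}\xi\to\mathcal H\xi$ in norm. So Proposition 6 and (4) yield
$$t^{-2}\mathcal D_n(\nu_t)\le\tfrac12\langle\mathcal H\xi,\xi\rangle+o_P(1),$$
$$t^{-2}\mathcal D_n(\hat\rho_n)\ge\langle\mathcal H\xi,\xi_n\rangle-\tfrac12\langle\mathcal H\xi,\xi\rangle+\tfrac\alpha2\|\xi_n-\xi\|^2-o_P(1).$$
Both left sides are $O_P(1)$. Insert these estimates and (7) in (5), with $\theta=\min\{1/2,\sqrt n\,\delta_n+1/n\}$. The result is
$$\tfrac\alpha2\|\xi_n-\xi\|^2\le\langle V_n-\mathcal H\xi,\xi_n-\xi\rangle+o_P(1).$$
Hence
$$\|\xi_n-\xi\|\le\frac{2\beta}\alpha\|\mathcal H^{-1}V_n-\xi\|+o_P(1).\tag{8}$$

The sequence $\mathcal H^{-1}V_n$ is tight in $\mathcal T$. Given $\eta>0$, there are therefore finitely many test fields $\xi$ such that, with probability at least $1-\eta$, one of them lies within $\eta$ of $\mathcal H^{-1}V_n$. Apply (8) to each of them and let $\eta\downarrow0$. This gives $\xi_n-\mathcal H^{-1}V_n=o_P(1)$.

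Finally, put $U_{n,i}=(T_{\mu_i\to\hat\rho_n}\circ\nabla\varphi_i-\mathrm{id})/t$. The coupling $(Z,Z+tU_{n,i}(Z))$ is optimal for $\mathcal D_{\varphi_i}(\hat\rho_n)$. Comparing (1) and (2) gives, for each fixed $\xi$,
$$\alpha\|U_{n,i}-A_{\varphi_i}^{-1}S_{\varphi_i}\xi\|^2\le\beta\|\xi_n-\xi\|^2+o_P(1).$$
The same finite approximation proves the last assertion. ∎

## 3. Proof of Theorem 2

### 3.1 The Monge–Ampère system

**Lemma 7.** *Let the $\mu^i$ have densities $g_i$. Their barycenter $\rho$ is unique and a.c. There are $C^{1,1}$ functions $\varphi_i$ on $\mathbb R^d$, with $0\le D^2\varphi_i\le\lambda_i^{-1}I$ and $(\nabla\varphi_i)_\#\rho=\mu^i$, such that almost everywhere*
$$G_i\det D^2\varphi_i=\rho,\qquad h:=\sum_i\lambda_i\varphi_i-\tfrac12|x|^2\le0,\qquad\rho h=0,\tag{9}$$
*where $G_i=g_i\circ\nabla\varphi_i$.*

*Proof.* By [AC11, Propositions 3.5 and 3.8], $\rho$ is unique, and there are convex $\varphi_i$ with $h\le0$ everywhere and $h=0$ $\rho$-a.e., whose subdifferentials carry the optimal plans. These functions are finite, so $h=0$ on $\operatorname{supp}\rho$.

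Successively replace each $\varphi_i$ by the convex envelope $\tilde f$ of
$$f=\lambda_i^{-1}\Big(\tfrac12|x|^2-\sum_{j\ne i}\lambda_j\varphi_j\Big).$$
This increases $\varphi_i$, keeps $h\le0$, and changes nothing on $\operatorname{supp}\rho$. So the subdifferential still carries the plan.

For each $z$, the function $x\mapsto\frac12[\tilde f(x+z)+\tilde f(x-z)-|z|^2/\lambda_i]$ is convex and lies below $f$. Hence it lies below $\tilde f$. This gives the Hessian bound.

The Lipschitz map $\nabla\varphi_i$ sends null sets to null sets, so $\rho$ is a.c. Also, $\mu^i$-a.e. $y$ has exactly one preimage, namely $\nabla\varphi_i^*(y)$. The area formula now gives the first equation in (9). ∎

### 3.2 Improvement of flatness

We use the blow-up method for elliptic systems, in the spirit of [Ev]. The key point is that the free boundary term has the favorable sign in the energy estimate.

Call a tuple $Q$ of quadratic polynomials *admissible* if $\sum\lambda_iQ_i=\frac12|x|^2$. Write $A_i=D^2Q_i$. Given constants $c_i$, define
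$$\mathcal E(r,Q)=\frac1{r^2}\Big(\frac1{|B_r|}\int_{B_r}\sum_i|\varphi_i-Q_i|^2\Big)^{1/2}+\max_{i,j}|c_i\det A_i-c_j\det A_j| .$$

**Lemma 8.** *Fix $\Lambda\ge2$ and $\sigma\in(0,1)$. There are $\theta\in(0,\frac12)$, $\delta>0$ and $C_0$ with the following property.*

*Suppose (9) holds in $B_1$ for some functions $G_i,\rho$ and some $\varphi_i\in C^{1,1}$ with $0\le D^2\varphi_i\le\Lambda I$. Let $Q$ be admissible, and suppose*
$$\Lambda^{-1}I\le A_i\le\Lambda I,\qquad\Lambda^{-1}\le c_i\le\Lambda,\qquad\mathcal E(1,Q)\le\varepsilon,\qquad|G_i-c_i|\le\delta\varepsilon,$$
*where $0<\varepsilon\le\delta$. Then some admissible $Q'$ satisfies*
$$|A_i'-A_i|\le C_0\varepsilon,\qquad\mathcal E(\theta,Q')\le\theta^\sigma\varepsilon.$$

*Proof.* The constants $\theta$ and $C_0$ will come from a linear estimate depending only on $\Lambda,\lambda,d$. Suppose no $\delta$ works. Take a sequence of counterexamples with $\delta\to0$. We suppress its index and pass to subsequences freely.

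Put $v_i=\varphi_i-Q_i$, so that $\sum\lambda_iv_i=h$. Put $m_i=c_i\det A_i$ and
$$a_i=c_i\int_0^1\operatorname{cof}\big((1-s)A_i+sD^2\varphi_i\big)\,ds .$$
The symmetric matrices $a_i$ are uniformly bounded and uniformly positive definite, even where $D^2\varphi_i$ is singular. Their rows are divergence-free, since this holds for cofactor matrices of Hessians. Thus
$$\operatorname{div}(a_i\nabla v_i)=c_i(\det D^2\varphi_i-\det A_i)=\rho-m_1+f_i,\tag{10}$$
where $f_i=m_1-m_i+(c_i-G_i)\det D^2\varphi_i$. The functions $f_i/\varepsilon$ converge uniformly to constants $\ell_i=\lim(m_1-m_i)/\varepsilon\in[-1,1]$.

Test (10) with $\lambda_iv_i\eta^2$, where $\eta\in C_c^\infty(B_1)$, and sum over $i$. By (9), $(\rho-m_1)h=m_1|h|$. Therefore
$$\sum_i\lambda_i\int a_i\nabla v_i\cdot\nabla(v_i\eta^2)+m_1\int|h|\eta^2=-\sum_i\lambda_i\int f_iv_i\eta^2 .$$
Young's inequality gives
$$\int\eta^2\big(|\nabla v|^2+|h|\big)\le C_\eta\varepsilon^2.$$
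Hence $v/\varepsilon\to w$ strongly in $L^2_{\rm loc}$, with $\|w\|_{L^2(B_1)}\le C$. Moreover $h/\varepsilon\to0$ in $L^1_{\rm loc}$, so $w$ takes values in
$$V=\Big\{y\in\mathbb R^N:\sum_i\lambda_iy_i=0\Big\}.$$

Since $v\to0$ with bounded Hessians, weak continuity of minors shows that $a_i$ converges weak-\* to the constant positive definite matrix $\bar a_i=\lim c_i\operatorname{cof}A_i$. For a test function $\zeta$ with values in $V$, the term $\rho-m_1$ cancels from (10), leaving
$$\sum_i\lambda_i\int\frac{v_i}\varepsilon\,a_i:D^2\zeta_i=\sum_i\lambda_i\int\frac{f_i}\varepsilon\,\zeta_i .$$
We may pass to the limit, and get
$$\sum_i\lambda_i\int w_i\,\bar a_i:D^2\zeta_i=\sum_i\lambda_i\int\ell_i\zeta_i .$$

This is a constant-coefficient system for the $V$-valued function $w$. Its quadratic form $\sum\lambda_i\bar a_i\nabla w_i\cdot\nabla w_i$ is coercive. Interior estimates give $\|w\|_{C^3(B_{1/2})}\le C_0(\Lambda,\lambda,d)$. The system says that $\bar a_i:D^2w_i-\ell_i$ is independent of $i$.

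Let $P$ be the second-order Taylor polynomial of $w$ at $0$. Then $Q'=Q+\varepsilon P$ is admissible, and
$$c_i\det A_i'=m_1+\varepsilon\big(\bar a_i:D^2w_i(0)-\ell_i\big)+o(\varepsilon).$$
So the determinant term in $\mathcal E(\theta,Q')$ is $o(\varepsilon)$, and $\limsup\mathcal E(\theta,Q')/\varepsilon\le C_1\theta$ with $C_1=C_1(\Lambda,\lambda,d)$. Choosing $\theta$ with $C_1\theta<\theta^\sigma$ gives a contradiction. ∎

### 3.3 Conclusion

At $\rho$-a.e. point $x_0$, all of the following hold:

* each $\varphi_i$ is twice differentiable, and $\nabla\varphi_i(x_0)\in X_i$;
* equation (9) holds, with $\rho(x_0)>0$;
* $h$ vanishes to second order.

Fix such a point. The Taylor polynomials $Q_i$ at $x_0$ are admissible and have positive definite Hessians $A_i$. The number $G_i(x_0)\det A_i$ is independent of $i$. Each $G_i$ is positive and $C^{0,\sigma}$ near $x_0$.

Choose $\Lambda\ge\max\lambda_i^{-1}$ so that $G_i(x_0)$ and the eigenvalues of $A_i$ lie in $[2/\Lambda,\Lambda/2]$. Fix $0<\varepsilon\le\delta$ with $C_0\varepsilon/(1-\theta^\sigma)\le1/\Lambda$. For small $r$, the excess $\mathcal E$ of $Q$ on $B_r(x_0)$, with $c_i=G_i(x_0)$, is less than $\varepsilon$. We may also assume $[G_i]_{C^{0,\sigma}(B_{2r}(x_0))}r^\sigma\le\delta\varepsilon$. By continuity, the excess bound persists on $B_r(x)$, with $c_i=G_i(x)$, for all $x$ near $x_0$.

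The rescaling
$$\varphi_i\mapsto r^{-2}\big(\varphi_i(x+rz)-\tfrac12|x|^2-r\,x\cdot z\big)$$
preserves (9), the Hessian bounds and admissibility. We can therefore apply Lemma 8 on the balls $B_{\theta^jr}(x)$ successively, with $\theta^{j\sigma}\varepsilon$ in place of $\varepsilon$. The Hessians of the polynomials move by at most $1/\Lambda$ in total, so the hypotheses persist.

Thus $\varphi_i$ is within $Cs^{2+\sigma}$ of a quadratic polynomial, in root mean square on $B_s(x)$, for all $s\le r$ and all $x$ near $x_0$. Campanato's characterization [Cam] gives $\varphi_i\in C^{2,\sigma}$ near $x_0$. On a smaller neighborhood $D^2\varphi_i>0$, so $\rho>0$ and $h=0$ there.

On this neighborhood $u=(\varphi_i-\frac12|x|^2)_i$ takes values in $V$, and
$$\log\det D^2\varphi_i+\log g_i(\nabla\varphi_i)\quad\text{is independent of }i.$$
Suppose $k\ge1$. Take difference quotients and project onto $V$, using the inner product $\sum\lambda_iy_iy_i'$. This gives a strongly elliptic linear system whose coefficients and right side are bounded in $C^{0,\sigma}$. Interior Schauder estimates for systems [DN] give $u\in C^{3,\sigma}$, and inductively $u\in C^{k+2,\sigma}$.

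Let $U$ be the union of these neighborhoods, so $\rho(U)=1$. Each $\varphi_i$ is globally convex with positive definite Hessian on $U$. Hence $\nabla\varphi_i$ is a diffeomorphism of $U$ onto an open set $U_i\subseteq X_i$. This set has full $\mu^i$-measure, and so $|X_i\setminus U_i|=0$. Equation (9) gives the regularity of $\rho$. ∎

## 4. Proof of Theorem 3

We use two standard facts. First, $F$ is strictly convex under mixtures when the $\mu^i$ are a.c. [ZP, proof of Theorem 5]. Second, barycenters of a.c. tuples depend weakly continuously on the tuple and the weights. The second fact follows from tightness, weak lower semicontinuity of $W$, and uniqueness.

### 4.1 A model with a rigid hole

Write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{d-2}$. For $1\le j\le N$, let
$$e_j=\Big(\cos\frac{\pi j}N,\sin\frac{\pi j}N,0\Big),\qquad v_j=\Big(-\sin\frac{\pi j}N,\cos\frac{\pi j}N,0\Big).$$
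Summing roots of unity gives
$$\frac1N\sum_j(e_j\cdot x)^{2m}=4^{-m}\binom{2m}m|x'|^{2m}\qquad(0\le m<N).$$
So every polynomial $p$ of degree less than $N$ in $|x|^2$ can be written as
$$p(x)=\frac1N\sum_jf(e_j\cdot x,x'')$$
for some polynomial $f$. We use the polynomials
$$p_*=(|x|^2-1)^2\quad(N\ge3),\qquad p_a=(|x|^2-1)^2(|x|^2-a)\quad(N\ge4,\ |a|\le\tfrac12).$$
For each of them, $p\,\mathbf 1_{\{|x|\ge1\}}$ is convex and $C^1$, with positive definite Hessian where $|x|>1$.

For small $\varepsilon>0$, define on $\overline B_5$
$$\phi_j(x)=(e_j\cdot x)^2+\tfrac12|x''|^2-\varepsilon f(e_j\cdot x,x'')+\varepsilon p(x)\mathbf 1_{\{|x|\ge1\}}.$$
The first three terms form a uniformly convex function of the projection of $x$ onto $v_j^\perp$. Hence $\phi_j$ is convex and $C^1$, with positive definite Hessian where $|x|>1$. It is constant along every chord of $\overline B_1$ parallel to $v_j$.

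Let $\rho_0$ be uniform on the annulus $\mathcal A=\{1\le|x|\le2\}$. The *model measures* $\mu_0^j=(\nabla\phi_j)_\#\rho_0$ are a.c. For small $\varepsilon$ we have $\nabla\phi_j(\overline B_2)\subset B_5$, so they are supported in $B_5$. For equal weights,
$$h_0:=\sum_j\lambda_j\phi_j-\tfrac12|x|^2=-\varepsilon p\,\mathbf 1_{B_1}.$$
We also allow weighted unions of two models with the same $\varepsilon$. The same formula then holds, with $p$ replaced by the weighted average of the two polynomials.

Let $F_0$ be the model functional. Kantorovich duality gives
$$F_0(\nu)-F_0(\rho_0)\ge-\int h_0\,d\nu\tag{11}$$
for $\nu$ on $\overline B_5$. It extends to all $\nu\in\mathcal P_2(\mathbb R^d)$ by projecting onto $\overline B_5$.

Although $\rho_0$ has no mass in the hole, the potentials are determined there, and in a stable way.

**Lemma 9.** *Let $\gamma_k\to\rho_0$ and $\mu_k\to\mu_0^j$ weakly, with all measures in $\mathcal P_2$. Let $u_k$ be a convex function whose subdifferential carries an optimal plan from $\gamma_k$ to $\mu_k$. Then $u_k-u_k(0)\to\phi_j-\phi_j(0)$ and $\partial u_k\to\nabla\phi_j$, locally uniformly in $B_2$.*

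*Proof.* Every limit of the plans has cyclically monotone support, and so equals $(\mathrm{id},\nabla\phi_j)_\#\rho_0$ [Vil, Theorems 5.10 and 5.20]. Therefore each $(z,\nabla\phi_j(z))$ with $z\in\mathcal A$ is a limit of points $(z_k,y_k)\in\partial u_k$.

Any compact subset of $B_2$ lies in the interior of the convex hull of finitely many such $z$. For large $k$, $u_k$ is finite near that subset. For $y\in\partial u_k(x)$, monotonicity gives $y\cdot(z_k-x)\le y_k\cdot(z_k-x)$. These inequalities bound the subgradients uniformly on the subset.

So, along subsequences, $u_k-u_k(0)$ converges locally uniformly in $B_2$ to a convex function $u$. It satisfies $\nabla\phi_j(z)\in\partial u(z)$ on $\mathcal A\cap B_2$. The annulus is connected, so $u=\phi_j+c$ there.

Consider a chord of $\overline B_1$ parallel to $v_j$. The function $u$ takes the same value at both endpoints, and has there a subgradient orthogonal to $v_j$. By convexity it is constant on the chord. Thus $u=\phi_j+c$ on all of $B_2$. The subgradients converge because the limit is $C^1$. ∎

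**Corollary 10.** *The model has barycenter $\rho_0$ if and only if $h_0\le0$. In that case, let $L\subset\{h_0<0\}$ be compact. For all a.c. tuples and weights near those of the model, the barycenter gives no mass to $L$.*

*Proof.* If $h_0\le0$, then $\rho_0$ is the barycenter by (11).

Conversely, suppose $\rho_0$ is the barycenter. Take any sequence of a.c. tuples and weights converging to the model. Let $\rho_k$ be their barycenters and $h_k\le0$ the functions in (9). Then $\rho_k\to\rho_0$ weakly. Lemma 9 gives constants $c_k$ with $h_k-c_k\to h_0$ locally uniformly in $B_2$.

Now $h_k=0$ on $\operatorname{supp}\rho_k$, and these supports contain points converging to an interior point of $\mathcal A$. Hence $c_k\to0$. It follows that $h_0\le0$, and that $h_k<0$ on $L$ for large $k$. ∎

### 4.2 Discontinuity: part (a)

Take $p=p_*$, so that $h_0<0$ in $B_1$. By Corollary 10, the barycenter $\rho$ of any nearby positive tuple vanishes on $B_{1/2}$. Let $\varphi_j$ be its potentials from Lemma 7. The conjugate $\varphi_j^*$ is finite on $X$, and $T_{\mu^j\to\rho}=\nabla\varphi_j^*$. By Lemma 9, we may assume that $\nabla\varphi_j(B_{1/2})\subset X$.

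Let $y=\nabla\varphi_j(x)$ with $x\in B_{1/2}$. Then $x\in\partial\varphi_j^*(y)$. Since $\nabla\varphi_j^*\in\operatorname{supp}\rho$ almost everywhere in $X$, the set $\partial\varphi_j^*(y)$ also contains a point of $\operatorname{supp}\rho$. So $\varphi_j^*$ is not differentiable at $y$. No version of its gradient is continuous there.

It remains to estimate the size of $\nabla\varphi_j(B_{1/2})$. On the disc $v_j^\perp\cap\overline B_{1/4}$, the function $\varphi_j$ is uniformly close, up to a constant, to the uniformly convex function $\phi_j$. Therefore $\varphi_j(x)-y'\cdot x$ has a minimum in the relative interior of this disc for every $y'\in v_j^\perp$ near $\nabla\phi_j(0)$. So the projection of $\nabla\varphi_j(B_{1/2})$ onto $v_j^\perp$ contains a $(d-1)$-dimensional ball.

Finally, the components of the Gangbo–Święch map average to $T_{\mu^j\to\rho}$. So that map is discontinuous at the same points. ∎

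### 4.3 Spurious Karcher means: part (b)

Take $p=p_{1/2}$ and $\Omega=\{|x|^2<3/4\}$. The derivative of $(s-1)^2(s-\frac12)$ is $(s-1)(3s-2)$, which is negative at $s=3/4$. Thus
$$h_0(0)>0,\qquad h_0\le0\ \text{ off }\Omega,\qquad x\cdot\nabla h_0(x)>0\ \text{ on }\partial\Omega .$$

By (11) and strict convexity, $\rho_0$ is the unique minimizer of $F_0$ among measures with $\nu(\Omega)=0$. By Corollary 10 it is not the barycenter. So the model's barycenter gives positive mass to $\Omega$. By weak continuity, there is $m_0>0$ such that the barycenter of every nearby a.c. tuple gives $\Omega$ mass greater than $m_0$.

*The iteration cannot move mass into $\Omega$ from near $\rho_0$.* For a.c. $\gamma$, let $u_\gamma$ be the average of convex potentials of the maps $T_{\gamma\to\mu^j}$. One step sends $\gamma$ to $\gamma^+=(\nabla u_\gamma)_\#\gamma$. By Lemma 9, there is a weak neighborhood $\mathcal U$ of $\rho_0$ such that, for $\gamma\in\mathcal U$ and tuples near the model,
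$$x\cdot y>|x|^2\qquad\text{for all }x\in\partial\Omega,\ y\in\partial u_\gamma(x),$$
and these subdifferentials are nonempty. For $r>1$, monotonicity gives $x\cdot\nabla u_\gamma(rx)>|x|^2$ wherever the gradient exists. Hence $\nabla u_\gamma(rx)\notin\Omega$, and
$$\gamma^+(\Omega)\le\gamma(\Omega)\qquad\text{for }\gamma\in\mathcal U.\tag{12}$$

*The iteration stays in $\mathcal U$.* There is $\delta\in(0,m_0)$ such that, for tuples within $\delta$ of the model, the conditions
$$\gamma(\Omega)\le\delta,\qquad F(\gamma)\le F_0(\rho_0)+\delta\tag{13}$$
imply $\gamma\in\mathcal U$. Otherwise, tightness and lower semicontinuity would produce a second minimizer of $F_0$ among measures with $\nu(\Omega)=0$.

Conditions (13) hold when $\gamma_0$ is sufficiently $W$-close to $\rho_0$ and the tuple is sufficiently close to the model. Each step preserves absolute continuity and does not increase $F$ [ZP, Lemmas 1 and 2]. By (12) and induction, every iterate satisfies (13).

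By [ZP, Theorem 3], the iterates are $W$-precompact and their limit points are Karcher means. All iterates and limit points lie in the closed set $\{\gamma:\gamma(\Omega)\le\delta\}$. This set does not contain the barycenter. ∎

### 4.4 Slow convergence: part (c)

Take the two four-measure models with $a=\pm\frac12$, using the same $\varepsilon$. Give their members the weights $(1\pm\tau)/8$ respectively. Then $h_0=-\varepsilon p_{\tau/2}\mathbf 1_{B_1}$.

At $\tau=0$ we have $h_0\le0$, with strict inequality on the shell $L=\{\frac14\le|x|\le\frac34\}$. By Corollary 10, there is an open ball $\mathcal B$ in the weight simplex, centered at equal weights, such that $\rho_\lambda(L)=0$ for all $\lambda\in\mathcal B$ and all nearby a.c. tuples. Here $\rho_\lambda$ is the barycenter with weights $\lambda$.

The function $m(\lambda)=\rho_\lambda(B_{1/2})$ is jointly continuous in the weights and the tuple. Any change in this mass must cross the empty shell, so
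$$W^2(\rho_\lambda,\rho_{\lambda'})\ge\tfrac14|m(\lambda)-m(\lambda')|\qquad(\lambda,\lambda'\in\mathcal B).\tag{14}$$

For the model, $m=0$ at $\tau=0$. For small $\tau>0$ we have $h_0(0)>0$, so $\rho_0$ is not the barycenter. Since $h_0\le0$ off $B_{1/2}$, (11) then forces $m>0$. By continuity, for every nearby tuple, $m$ is nonconstant on a ball $\mathcal B'$ compactly contained in $\mathcal B$. Fix such a tuple.

Take $C>\operatorname{dist}(\mathcal B',\partial\mathcal B)^{-2}$. For $\lambda^0\in\mathcal B'$, the function $m(\lambda)-C|\lambda-\lambda^0|^2$ attains its maximum over $\mathcal B$, because $0\le m\le1$. If $\lambda^0$ were always a maximizer, then $|m(\lambda)-m(\lambda')|\le C|\lambda-\lambda'|^2$ on $\mathcal B'$. This would make $m$ constant there.

So for some $\lambda^0$ there is a maximizer $\lambda^*\ne\lambda^0$. With $\ell=2C(\lambda^*-\lambda^0)\ne0$,
$$m(\lambda)\le m(\lambda^*)+\ell\cdot(\lambda-\lambda^*)+C|\lambda-\lambda^*|^2\qquad(\lambda\in\mathcal B).$$

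Sample from the law $\sum\lambda_i^*\delta_{\mu^i}$. The empirical barycenter is $\rho_{\hat\lambda_n}$, where $\hat\lambda_n$ is the vector of observed frequencies. Since $\ell\neq0$ and $\sum\ell_i=0$, the variable $\sqrt n\,\ell\cdot(\hat\lambda_n-\lambda^*)$ has a nondegenerate centered Gaussian limit.

Hence, for small $c'>0$, the event $m(\hat\lambda_n)\le m(\lambda^*)-c'n^{-1/2}$ has probability at least $1/3$ for large $n$. Also $\hat\lambda_n\in\mathcal B$ with probability tending to one. Inequality (14) finishes the proof. ∎

Theorem 3(b) disproves the Zemel–Panaretos conjecture for every $N\ge4$. The construction does not decide the case $N=3$.
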